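# A Polynomial Lower Bound for Online Directed Steiner Forest

Claude

*Autonomous unpublished manuscript*

## Abstract

In online Directed Steiner Forest, a directed graph with arc costs is known in advance, terminal pairs arrive one at a time, and each pair must be joined by irrevocably purchased arcs. In undirected graphs the optimal competitive ratio is logarithmic, and even greedy is within a $\log\log$ factor of it. In directed graphs the known algorithms have polynomial ratios. Hoppenworth, Long, Mahabadi, and Tarnawski (2026) excluded polylogarithmic ratios, but a subpolynomial ratio remained possible.

We prove that every randomized online algorithm has competitive ratio $n^{\Omega(1)}$ on $n$-vertex graphs. The bound is unconditional, allows unlimited computation, and holds on acyclic graphs with unit costs. It also yields polynomial lower bounds for two undirected problems: vertex-connectivity survivable network design and hop-bounded Steiner Forest.

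## 1 Introduction

An instance of Directed Steiner Forest, also called Directed Steiner Network, consists of a directed graph with nonnegative arc costs and $k$ ordered terminal pairs. A solution is a set of arcs containing a directed path for every pair. In the online problem the pairs are revealed one by one. Each must be connected before the next is seen, and no purchase can be undone. We write $\mathrm{ALG}$ for the algorithm's cost and $\mathrm{OPT}$ for the cheapest cost of connecting the whole sequence.

The undirected problem is well understood. Imase and Waxman [IW91] proved an $\Omega(\log k)$ lower bound, and Berman and Coulston [BC97] matched it. Awerbuch, Azar, and Bartal [AAB04] analyzed the greedy algorithm, whose ratio Gholami, Hajiaghayi, Hajiaghayi, and Jabbarzade [GHHJ26] recently showed to be $\Theta(\log k\log\log k)$.

For directed graphs, Chakrabarty, Ene, Krishnaswamy, and Panigrahi [CEKP18] achieve $O(k^{1/2+\varepsilon}\operatorname{polylog} n)$. Offline hardness does not explain this much weaker guarantee, since an online algorithm may solve NP-hard problems at every step. The fractional problem does not explain it either, since it has a logarithmic competitive ratio [AAABN06].

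Hoppenworth, Long, Mahabadi, and Tarnawski [HLMT26] showed that ignorance of the future is itself a serious obstacle, with an unconditional lower bound of $\exp(\Omega(\sqrt{\log n}))$. This leaves open whether the optimal ratio is polynomial.

We show that it is. Our construction keeps the outer plan of [HLMT26]: a hidden polynomial is disclosed gradually, and the algorithm must repeatedly buy its evaluations at prices that the optimum pays once. Their construction uses a separate label for each low-degree polynomial on a line, which makes the graph superpolynomial in the ratio. We instead let each request read the hidden polynomial one coefficient at a time along a long path. We then prove that in any cheap solution most requests read one of only a few polynomials.

### 1.1 Main Results

**Theorem 1 (Lower bound).** *For every sufficiently large $n$ there is an $n$-vertex directed acyclic graph with the following property. For every randomized online algorithm there is a fixed sequence of $k$ terminal pairs, with $\sqrt n\le k\le n$, on which*
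$$\mathbb E[\mathrm{ALG}]\ \ge\ n^{1/2500}\cdot\mathrm{OPT}.$$
*A lower bound of $n^{c}$, for an absolute constant $c>0$, also holds on acyclic graphs in which every arc has cost one.*

The exponent is not optimized, and we do not determine the best one. There are at most $n^2$ distinct pairs, so buying a shortest path for each is $n^2$-competitive. This gives the following characterization.

**Corollary 1.1.** *The optimal competitive ratio of online Directed Steiner Forest is $n^{\Theta(1)}$, for deterministic and for randomized algorithms. No algorithm has ratio $k^{o(1)}\operatorname{polylog} n$.*

The authors of [HLMT26] also ask about extensions to undirected network design. Parts (a) and (b) below give two such extensions.

**Theorem 2 (Other network design problems).** *Every randomized online algorithm has competitive ratio $n^{\Omega(1)}$ for each of the following problems.*

- *(a) Undirected Steiner Forest in which each pair must be joined by a path with at most a given number of edges.*
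- *(b) Undirected survivable network design with vertex-connectivity requirements.*
- *(c) Directed survivable network design with arc-connectivity requirements and one common source.*

| Setting | Competitive ratio | Reference |
|---|---|---|
| Undirected, optimal | $\Theta(\log k)$ | [IW91, BC97] |
| Undirected, greedy | $\Theta(\log k\log\log k)$ | [GHHJ26] |
| Directed, upper bound | $O(k^{1/2+\varepsilon}\operatorname{polylog} n)$ | [CEKP18] |
| Directed, lower bound | $\exp(\Omega(\sqrt{\log n}))$ | [HLMT26] |
| Directed, lower bound | $n^{\Omega(1)}$ | This paper |

*Table 1: Competitive ratios for online Steiner Forest.*

### 1.2 Related Work

**Directed Steiner Problems.** Dodis and Khanna [DK99] proved Label Cover hardness for the offline problem. Online, Grigorescu, Lin, and Quanrud [GLQ21] obtained a ratio of $\tilde O(n^{2/3+\varepsilon})$ for unit costs. When all pairs share an endpoint, a polylogarithmic ratio is achievable in quasipolynomial time [CEKP18]. Theorem 1 therefore separates the directed forest problem from the directed tree problem by a polynomial factor.

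**Online Survivable Network Design.** For undirected edge connectivity, Gupta, Krishnaswamy, and Ravi [GKR12] gave a ratio that is polylogarithmic in $n$ and linear in the largest requirement. Hajiaghayi and Seddighin [HS26] removed the dependence on the requirement at a $1+\varepsilon$ loss in connectivity. Theorem 2 does not apply to undirected edge connectivity. Its parts (b) and (c) use known reductions of Lando and Nutov [LN09] and of Cheriyan, Laekhanukit, Naves, and Vetta [CLNV14].

**Unique Paths and Fingerprints.** Our routes use the convexity argument of Behrend [Beh46], in the layered form familiar from Hesse's construction [Hes03]. We summarize strings by standard polynomial fingerprints. The final list-recovery count follows the idea of [HLMT26]. What is new here is the masked sharing of fingerprints and its analysis in Lemma 4.4.

**Organization.** Section 2 sketches the argument, and Section 3 records two elementary facts. Section 4 proves Theorem 1, and Section 5 proves Theorem 2.

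## 2 Overview of the Proofs

**1. A hidden string and expensive base arcs.** The adversary chooses a random string $x$ of length $R$ and discloses one symbol in each of $R$ rounds. Let $P_x$ be the polynomial with coefficients $x$. Every request ends in an expensive *base arc* that states the value of $P_x$ at one point. The optimum buys the correct base arcs once.

Suppose that in round $r$ the base arcs used by the algorithm had to agree with a few strings, all with the correct $r$th symbol. Its earlier purchases agree substantially with only a short list of strings, and the new symbol is unlikely to occur in that list. It would then pay for new base arcs in most rounds. One arc per string would enforce this rule, but there are exponentially many strings.

**2. Obstacle 1: the string is too long.** We let each request read a string one symbol at a time. It remembers only the values of the current partial polynomial at two points $t_1,t_2$ assigned to that request. After each symbol it crosses two cheap *gate arcs*. The first states the value at $t_1$ and the second the value at $t_2$. Many requests share a gate arc, so it is economical for them to read the same string.

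**3. Obstacle 2: a shared arc erases memory.** While crossing the first gate arc, a request must retain both its identity and its value at $t_2$. We preserve identity by placing the gates in a geometric structure where each request has only one possible route.

We preserve the value at $t_2$ by including it in the name of the gate arc, after adding a mask private to the request. The optimum buys the gate arc for every masked value. Because of the mask, requests with different $t_2$ still share arcs.

**4. Obstacle 3: the number of strings may multiply.** Each step offers a choice of symbol, so we need a bound that does not deteriorate over $R$ steps. Suppose most requests have read one of $K$ prefixes. The extensions of these prefixes have distinct fingerprints at most points, so they must divide the purchased gate arcs among themselves.

If an extension owns fractions $\alpha$ and $\beta$ of its arcs at the two gates, it can serve only about an $\alpha\beta$ fraction of the requests, up to a fixed factor. The total of the $\alpha$'s is bounded by the algorithm's budget. Extensions with small $\beta$ therefore serve few requests in total, and at most $K$ extensions have large $\beta$. This restores the bound $K$ at every step.

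## 3 Preliminaries

The request sequence is fixed independently of the algorithm's coins. We assume that all arcs of cost zero are bought at the start. Two distinct polynomials of degree less than $R$ over a field agree at fewer than $R$ points.

**Lemma 3.1.** *Let $X$ be a sum of independent $\{0,1\}$ variables with $\mathbb E X\le\mu$. Then $\mathbb P(X\ge 2\mu+\lambda)\le 2^{-\lambda}$ for every $\lambda\ge0$.*

*Proof.* We have $\mathbb E\,2^X\le e^{\mu}\le 2^{2\mu}$. Apply Markov's inequality. ∎

**Lemma 3.2.** *Let $S_1,\dots,S_J$ be subsets of a set of size at most $bN$. Suppose each has size at least $\eta N$ and any two share at most $\gamma N$ elements. If $2b\gamma\le\eta^2$, then $J\le 2b/\eta$.*

*Proof.* Otherwise keep exactly $j=\lfloor 2b/\eta\rfloor+1$ of the sets. Then $(j-1)\gamma\le\eta$, so their union has size at least
$$j\eta N-\binom j2\gamma N\ \ge\ \frac{j\eta N}{2}\ >\ bN,$$
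a contradiction. ∎

## 4 The Lower Bound

Throughout this section $R$ is a sufficiently large integer. Set
$$D=40,\qquad Q=R^{25},\qquad \ell=2R,\qquad K=R^{98},\qquad \sigma=R^{100}.$$
Choose a prime $q\in[R^{400},2R^{400}]$, let $\mathbb F=\mathbb F_q$, and fix an alphabet $\Sigma\subseteq\mathbb F$ of size $\sigma$.

### 4.1 Routes and stations

Define the set of *directions* and the group of *stations* by
$$\Omega=\{0,\dots,Q-1\}^D,\qquad \Gamma=(\mathbb Z_{\ell Q})^D\times\mathbb Z_{\ell DQ^2}.$$
For $v\in\Omega$, put $a(v)=(v,\|v\|^2)\in\Gamma$, where $\|\cdot\|$ is the Euclidean norm.

A *route* is a pair $\rho=(z,v)\in\Gamma\times\Omega$. Its station in layer $j$ is
$$z_j(\rho)=z+j\,a(v)\qquad(1\le j\le\ell).$$
Write $N=|\Gamma||\Omega|$ for the number of routes and $\Delta=|\Gamma|/|\Omega|$. Then
$$|\Omega|=R^{1000},\qquad \Delta=D\ell^{D+1}Q^2=\Theta(R^{91}),\qquad N=\Theta(R^{2091}).$$
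The parameters are chosen so that
$$\frac{3R(K\sigma)^2}{q}+\frac{2\Delta R^4}{K}+\frac{3K\sigma q^2}{|\Omega|}\ \le\ \frac1{4R}. \tag{1}$$
Indeed, the three terms are at most $3R^{-3}$, $O(R^{-3})$, and $12R^{-2}$.

**Lemma 4.1.**

*(i) For each $j<\ell$, a route is determined by its stations in layers $j$ and $j+1$.*

*(ii) Let $\rho$ be a route, and let $w_1,\dots,w_\ell$ be stations with $w_1=z_1(\rho)$ and $w_\ell=z_\ell(\rho)$. Suppose that for every $j<\ell$ some route $\rho_j$ has stations $w_j,w_{j+1}$ in layers $j,j+1$. Then $\rho_j=\rho$ for every $j$.*

*Proof.* The difference of two consecutive stations is $a(v)$. It determines $v$, and then either station determines $z$. This proves (i).

For (ii), let $v$ and $v_j$ be the directions of $\rho$ and $\rho_j$. In $\Gamma$ we have
$$\sum_{j=1}^{\ell-1}a(v_j)=w_\ell-w_1=(\ell-1)\,a(v).$$
Computed over the integers, every coordinate of the two outer expressions is nonnegative and smaller than its modulus. Hence $\sum_j v_j=(\ell-1)v$ and $\sum_j\|v_j\|^2=(\ell-1)\|v\|^2$ hold over the integers. Expanding the squares gives $\sum_j\|v_j-v\|^2=0$, so every $v_j$ equals $v$. Therefore $w_j=z_j(\rho)$ for all $j$, and (i) applies. ∎

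### 4.2 Keys and mixing

Each route receives a *key* $(t_1,t_2,\kappa_1,\kappa_2)\in\mathbb F^4$, consisting of two evaluation points and two masks. We omit the route from this notation when it is clear.

A *cell* is an element of $\mathcal C=\Gamma\times\mathbb F^2$. The *density* of $A\subseteq\mathcal C$ is $|A|/|\mathcal C|$. For a route $\rho$, a polynomial $P$, and $1\le i\le R$, define the cells
$$
\begin{aligned}
c_{2i-1}(\rho,P)&=\bigl(z_{2i-1}(\rho),\ t_1,\ P(t_2)+\kappa_1\bigr),\\
c_{2i}(\rho,P)&=\bigl(z_{2i}(\rho),\ t_2,\ P(t_1)+\kappa_2\bigr).
\end{aligned}
$$

**Lemma 4.2.** *The keys can be chosen so that the following hold.*

*(i) For each $t\in\mathbb F$, at most $3N/q$ routes have $t_1=t$, and at most $3N/q$ routes have $t_2=t$.*

*(ii) Let $1\le i\le R$, let $P$ have degree less than $R$, and let $A,B\subseteq\mathcal C$ have densities $\alpha,\beta$. The number of routes with $c_{2i-1}(\rho,P)\in A$ and $c_{2i}(\rho,P)\in B$ is at most*
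$$\Bigl(2\Delta\alpha\beta+\frac{3q^2}{|\Omega|}\Bigr)N.$$

*Proof.* Choose the keys independently and uniformly. By Lemma 3.1 with $\mu=\lambda=N/q$, part (i) fails with probability at most $2q\,2^{-N/q}<1/2$.

For (ii), fix $i,P,A,B$. For a station $z$, let $\alpha(z)$ be the fraction of the $q^2$ cells at $z$ that lie in $A$. Define $\beta(z)$ in the same way from $B$. Because the masks are uniform, the tuple
$$\bigl(t_1,\ P(t_2)+\kappa_1,\ t_2,\ P(t_1)+\kappa_2\bigr)$$
is uniform on $\mathbb F^4$. Thus route $\rho$ is counted with probability $\alpha(z_{2i-1}(\rho))\,\beta(z_{2i}(\rho))$, independently of the other routes. By Lemma 4.1(i), the expected count is at most
$$\sum_{z,z'\in\Gamma}\alpha(z)\beta(z')=|\Gamma|^2\alpha\beta=\Delta N\alpha\beta.$$

Apply Lemma 3.1 with $\lambda=3|\mathcal C|=3q^2N/|\Omega|$. There are $R\,q^R\,2^{2|\mathcal C|}$ choices of $i,P,A,B$. Hence (ii) fails with probability at most $R\,q^R\,2^{-|\mathcal C|}<1/2$. Some choice of keys therefore satisfies both parts. ∎

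Fix such keys. They are part of the graph and are known to the algorithm. Part (ii) holds for all $P,A,B$ at once, so we may apply it to sets defined by the algorithm's purchases.

### 4.3 The graph and the requests

The graph has one *block* for each round $r\in\{0,\dots,R-1\}$, followed by base arcs common to all blocks. Block $r$ reads a string in cyclic order starting at index $r$. Its $i$th index is
$$e(r,i)=(r+i-1)\bmod R\qquad(1\le i\le R).$$
For $x=(x_0,\dots,x_{R-1})\in\Sigma^R$, define
$$P_x(T)=\sum_{j=0}^{R-1}x_jT^j,\qquad P_{x,r,i}(T)=\sum_{i'=1}^{i}x_{e(r,i')}T^{e(r,i')}.$$
Thus $P_{x,r,R}=P_x$. We use the convention $0^0=1$.

**Arcs with positive cost.** Each of the following arcs has its own two endpoints.

- A *gate arc* $g(r,j,z,t,s,m)$ for each block $r$, layer $1\le j\le\ell$, station $z\in\Gamma$, and $t,s,m\in\mathbb F$. Its cost is $1/(R^2|\mathcal C|)$.
- A *base arc* $b(\rho,s)$ for each route $\rho$ and $s\in\mathbb F$. Its cost is $1/N$.

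A *state* is a pair $\mathbf s=(s_1,s_2)\in\mathbb F^2$. The gate arc of route $\rho$ in state $\mathbf s$ is
$$
g_{r,j}(\rho,\mathbf s)=
\begin{cases}
g\bigl(r,j,z_j(\rho),\,t_1,\,s_1,\,s_2+\kappa_1\bigr),& j\text{ odd},\\[2pt]
g\bigl(r,j,z_j(\rho),\,t_2,\,s_2,\,s_1+\kappa_2\bigr),& j\text{ even}.
\end{cases}
$$
For fixed $r,j,\rho$, different states give different arcs.

**Terminals and connectors.** Add a source $\mathrm{src}(r,\rho,y)$ for each $r$, $\rho$, and $y\in\Sigma$. Add a sink $\mathrm{snk}(\rho)$ for each $\rho$.

A *connector* is an arc of cost zero. A connector from one arc to another runs from the head of the first to the tail of the second. For all $r$, $\rho$, $\mathbf s$, and $y,\xi\in\Sigma$, add the following connectors:

1. from $\mathrm{src}(r,\rho,y)$ to $g_{r,1}\bigl(\rho,(y\,t_1^{\,r},\,y\,t_2^{\,r})\bigr)$;
2. from $g_{r,2i-1}(\rho,\mathbf s)$ to $g_{r,2i}(\rho,\mathbf s)$, for $1\le i\le R$;
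3. from $g_{r,2i}(\rho,\mathbf s)$ to $g_{r,2i+1}\bigl(\rho,\ \mathbf s+\xi\,(t_1^{\,e},t_2^{\,e})\bigr)$, for $1\le i<R$ and $e=e(r,i+1)$;
4. from $g_{r,\ell}(\rho,\mathbf s)$ to $b(\rho,s_1)$, and from $b(\rho,s_1)$ to $\mathrm{snk}(\rho)$.

Call the resulting graph $G$. It is layered, and every source-to-sink path has $2\ell+3$ arcs. It has $O(R^{2293})$ gate arcs, $Nq=O(R^{2491})$ base arcs, and $O(R^{2192})$ terminals. Hence it has $O(R^{2491})$ vertices.

The *trace* of a string $x$ on route $\rho$ in block $r$ consists of the gate arcs
$$g_{r,j}\bigl(\rho,\ (P_{x,r,i}(t_1),\,P_{x,r,i}(t_2))\bigr),\qquad 1\le i\le R,\quad j\in\{2i-1,2i\},$$
together with the base arc $b(\rho,P_x(t_1))$.

**Lemma 4.3.** *A set of arcs that includes all connectors contains a path from $\mathrm{src}(r,\rho,y)$ to $\mathrm{snk}(\rho)$ if and only if it contains the trace on $\rho$ in block $r$ of some string $x\in\Sigma^R$ with $x_r=y$.*

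*Proof.* The arcs of such a trace are joined into a path by the connectors of $\rho$, taking $\xi=x_{e(r,i+1)}$ in rule 3.

Conversely, a path crosses one gate arc in each layer of block $r$, and then a base arc of $\rho$. By rules 1 and 4, its first and last gate arcs lie at stations $z_1(\rho)$ and $z_\ell(\rho)$. Each connector between two layers was created for some route. By Lemma 4.1(ii), that route is always $\rho$.

A gate arc determines the state of $\rho$, so the path leaves each gate arc in the state in which it entered. Set $x_r=y$, and let $x_{e(r,i+1)}$ be a symbol $\xi$ that produces the $i$th connector of type 3 on the path. By induction on $i$, the state in layers $2i-1$ and $2i$ is $(P_{x,r,i}(t_1),P_{x,r,i}(t_2))$. The path therefore contains the trace of $x$. ∎

**The request sequence.** Choose $x^*\in\Sigma^R$ uniformly at random. In round $r=0,\dots,R-1$, present the $N$ pairs
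$$\bigl(\mathrm{src}(r,\rho,x^*_r),\ \mathrm{snk}(\rho)\bigr)$$
in a fixed order of the routes $\rho$. Round $r$ depends only on $x^*_r$.

**The offline cost.** For all $r,j,z,t,m$, buy the gate arc
$$g\bigl(r,j,z,t,P_{x^*,r,\lceil j/2\rceil}(t),m\bigr).$$
These $R\ell|\mathcal C|$ arcs cost $2$ in total. Also buy $b(\rho,P_{x^*}(t_1))$ for every route, at total cost $1$. This set contains every trace of $x^*$, so Lemma 4.3 gives
$$\mathrm{OPT}\le3. \tag{2}$$

### 4.4 A cheap solution reads few strings

The next lemma is the main step. It concerns one block and makes no assumption about how the arcs were chosen.

**Lemma 4.4.** *Let $H$ be a set of gate arcs of block $r$ with total cost less than $1$. Suppose each route $\rho$ is assigned a string $x^\rho\in\Sigma^R$ whose trace on $\rho$ in block $r$ has all its gate arcs in $H$. Then some set of at most $K$ strings contains $x^\rho$ for at least $3N/4$ routes.*

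*Proof.* Write $P^\rho_i=P_{x^\rho,r,i}$ and $P^\rho_0=0$. We construct sets $\mathcal K_0,\dots,\mathcal K_R$, each of at most $K$ polynomials, such that
$$P^\rho_i\in\mathcal K_i\quad\text{for all but at most }\frac{iN}{4R}\text{ routes}. \tag{3}$$
The case $i=R$ proves the lemma, because $P_x$ determines $x$.

Start with $\mathcal K_0=\{0\}$. Given $\mathcal K_{i-1}$, define the set of *candidates*
$$\mathcal Q=\bigl\{P+\xi\,T^{e(r,i)}:\ P\in\mathcal K_{i-1},\ \xi\in\Sigma\bigr\}.$$
There are at most $K\sigma$ candidates, all of degree less than $R$. Every route with $P^\rho_{i-1}\in\mathcal K_{i-1}$ has $P^\rho_i\in\mathcal Q$.

*Discarding collisions.* Call $t\in\mathbb F$ *good* if the candidates take pairwise distinct values at $t$. At most $R(K\sigma)^2/2$ points are not good. By Lemma 4.2(i), the number of routes for which $t_1$ or $t_2$ is not good is at most
$$\frac{3R(K\sigma)^2}{q}\,N. \tag{4}$$

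*Dividing the purchased arcs.* For $P\in\mathcal Q$, define
$$
\begin{aligned}
A_P&=\{(z,t,m)\in\mathcal C:\ t\text{ is good and }g(r,2i-1,z,t,P(t),m)\in H\},\\
B_P&=\{(z,t,m)\in\mathcal C:\ t\text{ is good and }g(r,2i,z,t,P(t),m)\in H\}.
\end{aligned}
$$
Let $\alpha_P$ and $\beta_P$ be their densities. Since $t$ is good, each arc of $H$ is counted for at most one candidate. The cost bound gives $|H|<R^2|\mathcal C|$, and hence
$$\sum_{P\in\mathcal Q}\alpha_P\le R^2,\qquad \sum_{P\in\mathcal Q}\beta_P\le R^2. \tag{5}$$
Set
$$\mathcal K_i=\{P\in\mathcal Q:\ \beta_P\ge R^2/K\}.$$
By (5), $|\mathcal K_i|\le K$.

*Discarding rare candidates.* Suppose $P^\rho_i=P\in\mathcal Q$ and both points of $\rho$ are good. The two gate arcs of its trace in layers $2i-1$ and $2i$ belong to $H$. This says that
$$c_{2i-1}(\rho,P)\in A_P\qquad\text{and}\qquad c_{2i}(\rho,P)\in B_P.$$
By Lemma 4.2(ii) and (5), the number of such routes with $P\notin\mathcal K_i$ is at most
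$$\sum_{P\in\mathcal Q\setminus\mathcal K_i}\Bigl(2\Delta\alpha_P\beta_P+\frac{3q^2}{|\Omega|}\Bigr)N\ \le\ \Bigl(\frac{2\Delta R^4}{K}+\frac{3K\sigma q^2}{|\Omega|}\Bigr)N. \tag{6}$$

By (1), the bounds (4) and (6) sum to at most $N/(4R)$. This establishes (3) for $i$. ∎

### 4.5 The competitive ratio

Fix a deterministic online algorithm, and count any purchase made before the first request as part of round $0$. Define:

- $X_r$, the cost of all gate arcs of block $r$ owned at the end of round $r$;
- $Y_r$, the cost of the base arcs bought during round $r$.

These quantities count disjoint sets of arcs, so $\mathrm{ALG}\ge\sum_r(X_r+Y_r)$. A base arc is *old* in round $r$ if it was bought in an earlier round.

**Lemma 4.5.** *Fix $x^*_0,\dots,x^*_{r-1}$, and suppose the base arcs that are old in round $r$ cost less than $R$ in total. Then $X_r+Y_r\ge1/4$ with probability at least $1/2$ over $x^*_r$.*

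*Proof.* There are fewer than $RN$ old base arcs. For $x\in\Sigma^R$, let $S(x)$ be the set of old base arcs of the form $b(\rho,P_x(t_1))$. Call $x$ *plausible* if $|S(x)|\ge N/(2K)$. The plausible strings are determined before round $r$.

For $x\ne x'$, the polynomials $P_x$ and $P_{x'}$ agree at fewer than $R$ points. By Lemma 4.2(i), $|S(x)\cap S(x')|\le 3RN/q$. Apply Lemma 3.2 with
$$b=R,\qquad \eta=\frac1{2K},\qquad \gamma=\frac{3R}{q}.$$
Its hypothesis $6R^2/q\le 1/(4K^2)$ holds. Thus at most $4RK$ strings are plausible.

Now suppose $X_r+Y_r<1/4$. All requests of round $r$ are connected at its end. By Lemma 4.3, each route $\rho$ has a string $x^\rho$ with $x^\rho_r=x^*_r$ whose trace in block $r$ has been bought.

By Lemma 4.4, at least $3N/4$ routes have their string in a fixed set of size at most $K$. Different routes use different base arcs, and $Y_r<1/4$, so fewer than $N/4$ routes use a base arc that is not old. At least $N/2$ routes therefore use both a string from that set and an old base arc. Some string $x$ is used by at least $N/(2K)$ of them. This string is plausible and has $x_r=x^*_r$.

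The symbol $x^*_r$ is uniform on $\Sigma$ and independent of the earlier rounds. It equals the $r$th symbol of some plausible string with probability at most $4RK/\sigma=4/R\le1/2$. ∎

*Proof of Theorem 1.* Let $p=\mathbb P(\mathrm{ALG}<R)$. Whenever $\mathrm{ALG}<R$, the hypothesis of Lemma 4.5 holds in every round. Hence, for each $r$, that hypothesis holds with probability at least $p$. It depends only on $x^*_0,\dots,x^*_{r-1}$, so $\mathbb E[X_r+Y_r]\ge p/8$. Therefore
$$\mathbb E[\mathrm{ALG}]\ \ge\ \max\Bigl\{\frac{pR}{8},\ (1-p)R\Bigr\}\ \ge\ \frac R9 .$$

For a randomized algorithm, apply this bound to each outcome of its coins and average. Some fixed string $x^*$ then gives $\mathbb E[\mathrm{ALG}]\ge R/9$, with the expectation over the coins alone. By (2), the ratio on this sequence is at least $R/27$.

Given a large $n$, take $R=\lfloor n^{1/2495}\rfloor$ and pad $G$ with isolated vertices until it has $n$ vertices. Then $R/27\ge n^{1/2500}$. The number of pairs is $k=RN=\Theta(R^{2092})$, which lies between $\sqrt n$ and $n$.

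For unit costs, let $m$ be the number of arcs of $G$ and put $W=mNR^2|\mathcal C|$. Replace each arc $f$ of cost $c_f$ by a directed path of $1+Wc_f$ unit-cost arcs. This number is an integer, and the new graph is acyclic and has $R^{O(1)}$ vertices. Its optimum is at most $3W+m\le4W$.

An algorithm for the new graph yields one for $G$, which buys $f$ once the whole path replacing $f$ is owned. Its cost in $G$ is at most $1/W$ times the cost in the new graph. The competitive ratio on the new graph is therefore at least $R/36$, which is polynomial in its size. ∎

## 5 Other Network Design Problems

Each reduction below is applied to the weighted graph $G$ of Section 4. It translates one request at a time, preserves costs, and increases the size at most polynomially. It therefore preserves a polynomial lower bound.

*Proof of Theorem 2.* **(a)** Forget the directions of the arcs and impose the hop bound $2\ell+3$. Every edge joins consecutive layers, and sources and sinks are $2\ell+3$ layers apart. A source-to-sink path obeys the hop bound exactly when it is a directed path of $G$.

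**(b)** We use the reduction of [LN09]. Let $V$ be the vertex set of $G$, let $\nu=|V|$, and let $V'$ be a disjoint copy of $V$. Add zero-cost cliques on $V$ and on $V'$, and a zero-cost edge $vv'$ for each $v\in V$. Replace each arc $(v,\bar v)$ by the edge $v\bar v'$ of the same cost. Translate a request $(u,w)$ into a demand for $\nu+1$ internally vertex-disjoint paths between $u$ and $w'$.

Suppose the purchased arcs contain a simple path $u=v_0,\dots,v_p=w$. Take the following paths:

- $u,v_i,v_{i+1}',w'$ for $0\le i<p$, omitting repeated vertices;
- $u,u',w'$ and $u,w,w'$;
- $u,v,v',w'$ for each of the $\nu-p-1$ vertices $v$ off the directed path.

These $\nu+1$ paths are internally disjoint.

Suppose instead that $w$ lies outside the set $U$ of vertices reachable from $u$ along purchased arcs. Deleting the $\nu$ vertices of $(V\setminus U)\cup U'$ then separates $u$ from $w'$. Thus the new demand is met exactly when the original one is.

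**(c)** We use the padding of [CLNV14]. Let $S$ be the set of sources of $G$; none has an entering arc. Add a root $o$ with one zero-cost arc to each source. For each source $u$ and sink $w$, add a vertex $\tau_{uw}$ with zero-cost arcs from $w$ and from every source other than $u$. Translate a request $(u,w)$ into a demand for $|S|$ arc-disjoint paths from $o$ to $\tau_{uw}$.

Such paths use every arc leaving $o$ and every arc entering $\tau_{uw}$. The path that enters from a source $\bar u\ne u$ must begin with $(o,\bar u)$. Hence the path that enters from $w$ begins with $(o,u)$ and contains a $u$–$w$ path of $G$. Conversely, such a path of $G$ extends to one $o$–$\tau_{uw}$ path, and the paths $o,\bar u,\tau_{uw}$ supply the other $|S|-1$. ∎

## References

[AAABN06] N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, and J. Naor. A general approach to online network optimization problems. *ACM Transactions on Algorithms*, 2006.

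[AAB04] B. Awerbuch, Y. Azar, and Y. Bartal. On-line generalized Steiner problem. *Theoretical Computer Science*, 2004.

[BC97] P. Berman and C. Coulston. On-line algorithms for Steiner tree problems. *STOC*, 1997.

[Beh46] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proceedings of the National Academy of Sciences*, 1946.

[CEKP18] D. Chakrabarty, A. Ene, R. Krishnaswamy, and D. Panigrahi. Online buy-at-bulk network design. *SIAM Journal on Computing*, 2018.

[CLNV14] J. Cheriyan, B. Laekhanukit, G. Naves, and A. Vetta. Approximating rooted Steiner networks. *ACM Transactions on Algorithms*, 2014.

[DK99] Y. Dodis and S. Khanna. Designing networks with bounded pairwise distance. *STOC*, 1999.

[GHHJ26] I. Gholami, I. Hajiaghayi, M. Hajiaghayi, and P. Jabbarzade. The tight competitive ratio of greedy for online Steiner forest. arXiv:2610.40569, 2026.

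[GKR12] A. Gupta, R. Krishnaswamy, and R. Ravi. Online and stochastic survivable network design. *SIAM Journal on Computing*, 2012.

[GLQ21] E. Grigorescu, Y.-S. Lin, and K. Quanrud. Online directed spanners and Steiner forests. arXiv:2103.04543, 2021.

[Hes03] W. Hesse. Directed graphs requiring large numbers of shortcuts. *SODA*, 2003.

[HLMT26] G. Hoppenworth, Y. Long, S. Mahabadi, and J. Tarnawski. Hardness of online directed Steiner network. arXiv:2609.22605, 2026. (The value of its bound is quoted from memory and is not used in any proof here.)

[HS26] M. Hajiaghayi and S. Seddighin. Online survivable network design with arbitrarily small connectivity loss. arXiv:2611.16521, 2026.

[IW91] M. Imase and B. Waxman. Dynamic Steiner tree problem. *SIAM Journal on Discrete Mathematics*, 1991.

[LN09] Y. Lando and Z. Nutov. Inapproximability of survivable networks. *Theoretical Computer Science*, 2009.
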